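# Higher rational homotopy of the space of positively curved metrics on a sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the space of metrics of positive sectional curvature on the standard sphere $S^d$ has an element of infinite order in $\pi_k$ whenever $1\le k\le d-9$ and $d+k\equiv 3 \pmod 4$. These elements do not come from diffeomorphisms, and they keep infinite order in the space of metrics of positive scalar curvature. The result is also new for positive Ricci curvature.

## 1. Introduction

Let $\mathcal R^{\rm sec}(M)\subset\mathcal R^{\rm Ric}(M)\subset\mathcal R^{\rm scal}(M)$ be the spaces of metrics of positive sectional, Ricci and scalar curvature on $M$. On spheres, the base point is the round metric $g_\circ$. For $d+k+1=4m$ the Dirac operator defines the index difference
$$\iota\colon \pi_k\,\mathcal R^{\rm scal}(S^d)\to\mathbb Z .$$
It is nonzero for $d\gg k$ by Hanke–Schick–Steimle [HSS], and for all $d\ge6$ by Botvinnik–Ebert–Randal-Williams [BERW]. The problem of constructing higher homotopy classes in the spaces and moduli spaces of positive sectional and positive Ricci curvature is posed in [HSS].

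### Previous results

* Hitchin [Hi], Crowley–Schick and Crowley–Schick–Steimle [CSS] used diffeomorphisms to find elements of order two in $\pi_*\mathcal R^{\rm sec}(S^d)$.
* Krannich–Kupers–Randal-Williams [KKRW] proved $\pi_3\mathcal R^{\rm sec}(\mathbb{HP}^2)\otimes\mathbb Q\ne0$. Frenck [F1, F2] extended this, in a range of degrees, to positively curved simply connected spin manifolds with a nonzero rational Pontryagin class. See also [MS]. These classes come from diffeomorphisms too. On a sphere, $\iota$ vanishes on all such classes.
* Wraith [Wr] showed that $\mathcal R^{\rm Ric}(S^{4m-1})$ has infinitely many components for $m\ge2$. Higher rational homology of $\mathcal R^{\rm Ric}$ is known for certain connected sums of products of spheres [BEW, FR].
* Higher rational homotopy is known for the observer moduli spaces of positive Ricci and intermediate Ricci curvature on odd spheres [BWW, ReW]. Those classes are detected in the classifying space of the diffeomorphism group, so they do not lift to the space of metrics. Hertl [He] found classes in the observer moduli space of positive sectional curvature on $\mathbb{CP}^n$.
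* He–Liu–Yau [HLY] constructed positively curved metrics on all homotopy $7$-spheres. Their method was extended in [DHZ, GG1, CDZ], and Galaz-García [GG2] obtained positively curved exotic spheres in infinitely many dimensions. These are existence results for individual metrics.

To my knowledge, no element of infinite order was known in $\pi_k\mathcal R^{\rm sec}(S^d)$ or $\pi_k\mathcal R^{\rm Ric}(S^d)$ for any $k\geq1$ and $d\ge5$.

### New results

**Theorem A.** *Let $d\ge8$, $k\ge0$ and $d+k+1=4m$. Assume that $m=3$ or $d\ge4\lceil m/2\rceil+2$. Then*
$$\iota\colon\pi_k\,\mathcal R^{\rm sec}(S^d)\to\mathbb Z$$
*has infinite image. The assumption holds whenever $k\le d-9$, and whenever $k\le3$.*

For example, $\pi_3\mathcal R^{\rm sec}(S^8)$, $\pi_2\mathcal R^{\rm sec}(S^9)$, $\pi_1\mathcal R^{\rm sec}(S^{10})$ and $\pi_5\mathcal R^{\rm sec}(S^{10})$ contain elements of infinite order. The case $k=0$ is close to the Eells–Kuiper computation of [GG2]. The main new content is $k\ge1$.

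Let $\mathrm{Diff}_{x_0}$ be the group of diffeomorphisms that fix a point $x_0$ and act trivially on its tangent space. Let $\mathrm{Diff}^+$ be the group of orientation preserving diffeomorphisms.

**Corollary B.** *Let $(d,k)$ be as in Theorem A, with $k\ge1$. Let $\mathcal R$ be any of $\mathcal R^{\rm sec}(S^d)$, $\mathcal R^{\rm Ric}(S^d)$, $\mathcal R^{\rm scal}(S^d)$.*

1. *There is a class in $\pi_k\mathcal R^{\rm sec}(S^d)$ that has infinite order in $\pi_k(\mathcal R)$, in $H_k(\mathcal R)$, and in $\pi_k(\mathcal R/\mathrm{Diff}_{x_0})$. No nonzero multiple of it comes from $\pi_k\mathrm{Diff}(S^d)$.*
2. *If $d\equiv2\pmod4$, the moduli space $\mathcal R/\mathrm{Diff}^+(S^d)$ has infinite fundamental group at $[g_\circ]$.*

### Method

The key idea of [F1], following [KKRW], is to perturb the Pontryagin classes of a bundle by a square-zero class from the base. The vanishing of the signature then determines the top Pontryagin class and forces $\hat A\ne0$. This requires a fibre with nonzero Pontryagin classes.

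We apply the idea to a *filling* of a family of spheres. The filling closes up to a perturbed $\mathbb{HP}^b$-fibration, and the $\hat A$-genus of that fibration is the index difference of the family.

The metrics come from a family version of the He–Liu–Yau construction on Sperança's twisted spheres [Sp]. We give a direct proof that needs no gluing theorem. The filling is a parametrised form of the one in [DHZ, CDZ, GG2]. Two further steps give the full range of degrees: we let the quaternionic structure of $\mathbb R^d$ vary over a product of spheres, and we construct a suspension that preserves positive sectional curvature and the index. No result of [HLY, DHZ, CDZ, GG1, GG2] is assumed.

Besides classical results, we use the following theorem.

**Theorem** (Randal-Williams [RW, Theorem 4.1]). *For even $d\ge6$, the groups $\pi_r B\mathrm{Diff}_\partial(D^d)$ are torsion for $1\le r\le d-5$.*

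We abbreviate "positive scalar curvature" to "psc".

## 2. The index difference

Let $X^{4m}$ be a compact spin manifold whose metric is a product near $\partial X$ and psc on $\partial X$. The Atiyah–Patodi–Singer index $\operatorname{ind}X$ has these standard properties [APS, GL, KS]:

* It depends on the metric only through the psc path component of the boundary metric.
* It is additive under gluing.
* It vanishes if $X$ has psc.
* It equals $\hat A(X)$ if $X$ is closed.

Let $B^k$ be closed and stably framed, and let $g=(g_y)_{y\in B}$ be a smooth family of psc metrics on $S^d$. Choose a metric $g_B$ and a horizontal distribution on $B\times S^d$. For large $R$, the submersion metric $g^{\rm tot}=R^2g_B+g_y$ has psc, and its psc path component does not depend on these choices. Put
$$\iota(B,g)=\operatorname{ind}(B\times D^{d+1}),\qquad\text{with boundary metric }g^{\rm tot}.$$

Suppose $(B,g)$ bounds a psc family over a stably framed manifold $B'$. Then $B'\times S^d$ has psc, so $\iota(B,g)=\pm\hat A(\partial(B'\times D^{d+1}))=0$. Hence $\iota$ is a homomorphism on framed bordism. Rational framed bordism is rational homology, so $\iota(B,g)$ depends only on $g_*[B]\in H_k(\mathcal R^{\rm scal}(S^d);\mathbb Q)$, and it does so linearly. On spheres $B=S^k$ this is the index difference.

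The constant round family extends to a psc metric on $B\times D^{d+1}$. So $\iota(B,g)$ is also, up to the orientation convention, the index of the cylinder $[0,1]\times B\times S^d$ joining the round family to $g$.

## 3. Positive curvature on families of twisted spheres

Let $G=S^3$ be the group of unit quaternions, with its unit round metric. Call an orthogonal $G$-action on $\mathbb R^d$ *standard* if it is isomorphic to $\mathbb R^j\oplus\mathbb H^b$, with $G$ acting trivially on $\mathbb R^j$ and by scalars on $\mathbb H^b$.

A *twist* is a smooth map $\beta\colon S^{d-1}\to G$ with $\beta(qv)=q\beta(v)q^{-1}$. It defines an equivariant diffeomorphism $J_\beta(v)=\beta(v)^{-1}v$ of $S^{d-1}$, with inverse $v\mapsto\beta(v)v$. We obtain the $G$-manifold
$$\Sigma_\beta=D^d\cup_{J_\beta}D^d.$$

**Proposition 3.1.** *Consider a smooth family of standard actions and twists $\beta_y$, parametrised by a compact manifold. There is a smooth family of $G$-invariant metrics of positive sectional curvature on the $\Sigma_{\beta_y}$. Over the set $\{y:\beta_y\equiv1\}$, this family is homotopic in $\mathcal R^{\rm sec}(S^d)$ to the constant family $g_\circ$.*

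*Proof.* All estimates are uniform in $y$, which we suppress. We will choose a constant $\Lambda>0$, then a function $p$, and finally a small $\varepsilon>0$.

Given $\Lambda$, choose a smooth $p\colon\mathbb R\to\mathbb R$ with
$$p(t)=1-t^2\ \text{ for }t\le0,\qquad p''<0,\qquad p'>-\tfrac1{6\Lambda}.$$
Let $M=\{(t,v)\in\mathbb R\times\mathbb R^d:|v|^2=p(t)\}$, with the induced metric $g_M$. It is a strictly convex sphere. With $n=(p'^2+4p)^{1/2}$, its second fundamental form and the Hessian of $t$ are
$$\mathrm{II}=\tfrac1n\,(-p''dt^2+2|dv|^2),\qquad \operatorname{Hess}t=\tfrac{p'}{n}\,\mathrm{II}. \tag{1}$$

Glue the trivial principal $G$-bundles over the complements of the two poles by
$$(t,v,q)\mapsto(t,v,\beta(v/|v|)q).$$
Call the result $P\to M$. The formula $h\star(t,v,q)=(t,hv,hq)$ defines a free action on $P$ that commutes with the principal action. In each chart its quotient map is $(t,v,q)\mapsto(t,q^{-1}v)$. Hence $P/\!\star=\Sigma_\beta$, and the principal action induces the $G$-action on $\Sigma_\beta$.

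Both product connections are $\star$-invariant. Interpolate between them with a fixed cutoff function of $t$. This gives a $\star$-invariant connection $\theta$ that is a product connection on $\{t\ge-\frac23\}$. Put
$$g_P=g_M+r^2|\theta|^2,\qquad r=\varepsilon(1-\varepsilon^2\Lambda t).$$
By O'Neill's formula, it suffices to show that planes orthogonal to the $\star$-orbits have positive curvature.

*Step 1: the region $t\le-\frac12$.* Here $M$ is a round cap, and neither $g_M$ nor $\theta$ depends on $\Lambda$ or $p$. Write $g_P=e^{2\varphi}\bar g$, where
$$\varphi=\log(1-\varepsilon^2\Lambda t),\qquad \bar g=e^{-2\varphi}g_M+\varepsilon^2|\theta|^2 .$$
The metric $\bar g$ has totally geodesic fibres of curvature $\varepsilon^{-2}$. O'Neill's equations for the canonical variation [Be, 9.28 and 9.69] give the following, for unit vectors that are horizontal or vertical for $P\to M$:

* Horizontal planes have curvature at least $\frac12$.
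* Planes spanned by a horizontal and a vertical vector have nonnegative curvature.
* Curvature components with exactly one, two or three vertical entries are $O(\varepsilon)$, $O(1)$ and $0$, respectively.

These hold for $\varepsilon<\varepsilon_0(\Lambda)$ with constants independent of $\Lambda$, because $e^{-2\varphi}g_M\to g_M$ smoothly as $\varepsilon\to0$.

Every plane has a $\bar g$-orthonormal basis $e_1=X+X'$, $e_2=Y+Y'$, with $X\perp Y$ horizontal and $X'\perp Y'$ vertical. To find it, diagonalise the horizontal part of the metric on the plane. Put $\mu=|X||Y|$ and $\mu'=|X'||Y'|$. Expanding the curvature gives
$$\overline{\sec}\ \ge\ \tfrac12\mu^2+\varepsilon^{-2}\mu'^2-C\varepsilon\mu-C\mu\mu'\ \ge\ \tfrac12\varepsilon^{-2}\mu'^2-C_1\varepsilon^2,$$
with $C$ and $C_1$ independent of $\Lambda$.

The $\bar g$-Hessian of $\varphi$ vanishes on pairs of vertical vectors, and its mixed part is $O_\Lambda(\varepsilon^3)$. On the cap, $\operatorname{Hess}t=-t\,g_M\ge\frac12g_M$. The conformal change formula therefore gives
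$$e^{2\varphi}\sec\ \ge\ \overline{\sec}-\sum_{s=1}^2\overline{\operatorname{Hess}}\,\varphi(e_s,e_s)-|d\varphi|^2\ \ge\ \overline{\sec}+\tfrac12\varepsilon^2\Lambda(|X|^2+|Y|^2)-O_\Lambda(\varepsilon^3).$$
Since $\mu'^2=(1-|X|^2)(1-|Y|^2)$, we have $|X|^2+|Y|^2\ge1-\mu'^2$. Fix $\Lambda=2C_1+2$. For small $\varepsilon$,
$$e^{2\varphi}\sec\ \ge\ \tfrac12(\varepsilon^{-2}-\varepsilon^2\Lambda)\mu'^2+\varepsilon^2-O(\varepsilon^3)>0 .$$

*Step 2: the region $t\ge-\frac12$.* Here $g_P$ is the warped product $M\times_rS^3$. Let $K_1,K_2,K_3$ be the action fields on $M$ of an orthonormal basis of $\operatorname{Im}\mathbb H$. They satisfy $|K_s|\le1$.

If $X+X'$ is orthogonal to the $\star$-orbit, then $X'$ has components $-\langle K_s,X\rangle/r$ in the corresponding right-invariant orthonormal frame of the fibre. So two independent such vectors $X+X'$, $Y+Y'$ have independent projections $X,Y$.

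Put $W_s=\langle K_s,Y\rangle X-\langle K_s,X\rangle Y$. The warped product formula and (1) give the curvature numerator
$$R_M(X,Y,Y,X)+\Lambda\Big(\frac\varepsilon r\Big)^3\frac{p'}n\sum_{s=1}^3\mathrm{II}(W_s,W_s)+\frac{1-|dr|^2}{r^2}|X'\wedge Y'|^2. \tag{2}$$
By (1), $\langle K_s,\cdot\rangle=\frac n2\mathrm{II}(K_s,\cdot)$. Thus $W_s$ is, up to sign, $\frac n2$ times the contraction of $X\wedge Y$ with $K_s$ in the inner product $\mathrm{II}$. With the Gauss equation, this yields
$$\mathrm{II}(W_s,W_s)\le\tfrac{n^2}4\,\mathrm{II}(K_s,K_s)\,|X\wedge Y|_{\mathrm{II}}^2\le\tfrac n2\,R_M(X,Y,Y,X).$$
Take $\varepsilon$ so small that $|dr|<1$ and $0<(\varepsilon/r)^3\le2$. Since $p'>-\frac1{6\Lambda}$, expression (2) is at least $\frac12R_M(X,Y,Y,X)>0$.

*The homotopy.* If $\beta\equiv1$, then $\theta$ is a product connection everywhere, so Step 2 applies on all of $M$. It still applies while the coefficient $\Lambda$ in $r$ decreases to $0$ with $p$ fixed. It then applies for every constant $r$. As $r\to\infty$, the quotient metrics converge smoothly to $g_M$, which does not depend on $y$. Finally, deform $M$ to the round sphere through strictly convex hypersurfaces. ∎

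## 4. Suspension

The next construction is a metric analogue of Gromoll's map for diffeomorphisms of discs.

**Proposition 4.1.** *Let $n\geq2$, $k\ge1$ and $n+k+1=4m$. For every $h\in\pi_k\mathcal R^{\rm sec}(S^n)$ there is $g\in\pi_{k-1}\mathcal R^{\rm sec}(S^{n+1})$ with $\iota(g)=\pm\iota(h)$.*

*Proof.* Represent $h$ by a smooth family $h_{y,\tau}$, with $(y,\tau)\in\mathbb R^{k-1}\times\mathbb R$, that is round outside a compact subset of $(0,1)^k$. For small $\delta,\varepsilon>0$ and $t\in[1,e^{1/\delta}]$, put
$$g_y=dt^2+F(t)^2\,h_{y,\,\delta\log t},\qquad F(t)=\varepsilon\sqrt t .$$
The slices are round near both ends, and $0<F'<1$. So we can extend $F$ with $F''<0$ to close up both ends by rotationally symmetric positively curved caps, independent of $y$.

On $[1,e^{1/\delta}]$ the slices have shape operator $\mathsf S=\frac1{2t}(1+\delta\,h^{-1}\partial_\tau h)$. Let $\kappa>0$ be a lower bound for the curvature of the $h_{y,\tau}$. For small $\delta$ and $\varepsilon$ we have three estimates:

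* The radial curvature operator is $-\partial_t\mathsf S-\mathsf S^2=(1+O(\delta))/(4t^2)$.
* By the Gauss equation, planes tangent to a slice have curvature at least $\kappa/F^2-O(t^{-2})\ge\kappa/(2F^2)$.
* By the Codazzi equation, components with exactly one entry $\partial_t$ are $O(\delta/(tF))$ on unit vectors.

Every plane has an orthonormal basis $X,\ cY+s\,\partial_t$, with $X,Y$ orthonormal and tangent to the slice. Its curvature is at least
$$\frac{\kappa c^2}{2F^2}+\frac{s^2}{8t^2}-C\delta\frac{|cs|}{tF}.$$
This is positive for a fixed small $\delta$ and all small $\varepsilon$.

For $y$ outside a compact set, $g_y$ is the metric of one convex hypersurface of revolution, which we join to $g_\circ$. This defines $g\in\pi_{k-1}\mathcal R^{\rm sec}(S^{n+1})$.

To compare indices, let $h_{u,y,\tau}$, $u\in[0,1]$, be the linear interpolation from $g_\circ$ to $h_{y,\tau}$, reparametrised to be constant near $u=0,1$. The parameters at which it is not psc lie in the interior of a smooth closed disc $\Delta\subset(0,1)^{k+1}$. For small $\varepsilon$, the numbers $\iota(h)$ and $\iota(g)$ are, up to sign, the indices of
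$$\big([0,1]\times S^k\times S^n,\ \ du^2+g_{S^k}+\varepsilon^2h_{u,y,\tau}\big),$$
$$\big([0,1]\times S^{k-1}\times S^{n+1},\ \ du^2+g_{S^{k-1}}+dt^2+F^2h_{u,y,\delta\log t}\big).$$
For the second, we use that $R^2g_{S^{k-1}}+g_y$ has psc for all $R\ge1$ once $\varepsilon$ is small.

Both manifolds contain $\Delta\times S^n$ and have psc outside its interior. Near $\Delta\times S^n$, each metric is a base metric plus $\varepsilon^2$ times a family of fibre metrics. Deform these data in a collar of $\partial\Delta$ to be of product form. For small $\varepsilon$, this preserves psc in the collar.

By additivity, each index is now the index of $\Delta\times S^n$. The two psc families on $\partial\Delta$ differ only by the positive factor $t$, so they are homotopic. Hence the indices agree. ∎

## 5. The basic families

Fix integers $(j,b,i)$ such that
$$(j,b,i)=(0,2,0)\qquad\text{or}\qquad j=2,\quad 1\le i\le b-1 .$$
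In Sections 5–7 we put
$$d=4b+j,\qquad k=4i+3-j,\qquad m=b+i+1,\qquad N=(S^2)^{2i},\qquad B=N\times S^{3-j}.$$
Then $\dim B=k$ and $d+k+1=4m$. Moreover $d$ is even and $k\le d-5$.

**Lemma 5.1.** *There are an oriented real bundle $U\to N$ of rank $j$ and a quaternionic bundle $E\to N$ of rank $b$ with $U\oplus E\cong N\times\mathbb R^d$. If $j=2$, they can be chosen so that $a=e(U)$ satisfies $\int_Na^{2i}\ne0$.*

If $j=0$, then $N$ is a point. In that case we put $a=0$ and $a^0=1$.

*Proof.* Let $j=2$, and let $U_0$ be the plane bundle whose Euler class is the sum of the standard generators of $H^2(N)$. The stable splitting of $N$ into spheres is natural for products of based self-maps of $S^2$. For a sphere, the cokernel of $\widetilde{KSp}\to\widetilde{KO}$ is finite. So a product $\phi\colon N\to N$ of maps of suitable nonzero degree annihilates this cokernel for $N$.

Put $U=\phi^*U_0$. Then $2-[U]$ comes from $\widetilde{KSp}(N)$. Since $\dim N<4b$, it is the reduced class of a quaternionic bundle $E$ of rank $b$, and the stably trivial bundle $U\oplus E$ is trivial. ∎

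An orthogonal trivialisation of $U\oplus E$ gives a family of standard actions on $\mathbb R^d$, parametrised by $N$ and hence by $B$.

Let $\mathbb P=S(E)/G$, and let $\mathrm{Ad}=S(E)\times_GG\to\mathbb P$ be the adjoint bundle of groups. Write $S^{3-j}=D^{3-j}/\partial$, with base point $\infty$. Consider families of twists over $B$ that equal $1$ near $S(U)$ and near $N\times\{\infty\}$. Such a family is the same as a map over $\mathbb P$,
$$\big(D^{3-j}\times D(U)\big)\times_N\mathbb P\longrightarrow\mathrm{Ad},$$
that equals $1$ near the boundary. On each fibre this is a map $(D^3,\partial)\to(S^3,1)$. Let $\lambda$ be its degree.

**Lemma 5.2.** *There is such a family with $\lambda\ne0$ for which the bundle $\Sigma=\bigcup_y\Sigma_{\beta_y}\to B$ is smoothly trivial, by a trivialisation that is the identity over $N\times\{\infty\}$.*

*Proof.* We first need a section of a bundle of groups over $\mathbb P$ with fibre $\Omega^3S^3$. A section of degree one exists over the $1$-skeleton. For $r\geq1$, the obstruction to extending a section over an $(r+1)$-cell lies in the finite group $\pi_{r+3}(S^3)$. Taking the pointwise $q$-th power multiplies both the degree and these obstructions by $q$. After finitely many such steps we get a global section with $\lambda\ne0$, and we smooth it. (Compare [CDZ, GG2].)

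The clutching maps $J_{\beta_y}$ define a based map $\bar B\to\mathrm{Diff}(S^{d-1})$, where
$$\bar B=B/(N\times\{\infty\})=S^{3-j}\wedge N_+ .$$
The obstruction to a based lift to $\mathrm{Diff}(D^d)$ lies in the group $[\bar B,B\mathrm{Diff}_\partial(D^d)]_*$. This group is torsion, by induction over cells and Randal-Williams' theorem, because $\dim\bar B=k\le d-5$.

Precomposing with a self-map of $S^{3-j}$ of suitable nonzero degree kills the obstruction and keeps $\lambda\ne0$. A lift gives the required trivialisation. ∎

Proposition 3.1 now gives a map $g\colon B\to\mathcal R^{\rm sec}(S^d)$ that factors through $\bar B$ up to homotopy. The space $\bar B$ is homotopy equivalent to a wedge of spheres, so the image of $[B]$ in its homology is spherical. Hence
$$\text{there is }\gamma\in\pi_k\mathcal R^{\rm sec}(S^d)\text{ with }\iota(\gamma)=\iota(B,g). \tag{3}$$

## 6. A filling with positive scalar curvature

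Pull $U$, $E$ and $\mathbb P$ back to $B$. Let $S=D_+\cup D_-$ be the double of the disc bundle $D(\mathbb R\oplus U)\to B$, and put $Z=S\times_B\mathbb P$. Let $L\to\mathbb P$ be the tautological quaternionic line bundle, so that $S(L)=S(E)$.

The untwisted sphere bundle decomposes as
$$S(\mathbb R\oplus U\oplus E)=\big(D_+\times_BS(E)\big)\cup\big(\partial D_+\times_BD(E)\big).$$
We obtain $\Sigma$ by cutting the first piece along $D(U)\times_BS(E)$ and regluing by $J_\beta$. This turns the first piece into a principal $G$-bundle over $D_+\times_B\mathbb P$ that agrees with $S(L)$ near the boundary. Extend it by $S(L)$ over $D_-\times_B\mathbb P$. The result is the sphere bundle of a quaternionic line bundle $L'\to Z$.

Define, rounding corners equivariantly,
$$W=D(L')\ \cup_{D_-\times_BS(E)}\ \big(D_-\times_BD(E)\big).$$
Scalar multiplication is a semifree $G$-action on $W$, and $\partial W=\Sigma$ equivariantly. Using the trivialisation from Lemma 5.2, put
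$$\widehat W=W\cup_\Sigma(B\times D^{d+1}).$$
This is a closed manifold of dimension $4m$.

The projection $W\to S$ sends $\Sigma$ to $D_+$. So it extends to $\pi\colon\widehat W\to S$, sending $B\times D^{d+1}$ to $D_+$ over $B$. Over the interior of $D_-$, the map $\pi$ is the projective bundle of $E\oplus\mathbb H$, with fibre $\mathbb{HP}^b$.

The complement of the open disc bundle of $L'$ in $\widehat W$ is $(D_-\times_BD(E))\cup(B\times D^{d+1})$. The map $\pi$ takes these two pieces and their intersection to $D_-$, $D_+$ and $\partial D_\pm$ by homotopy equivalences. So it is a homotopy equivalence from this complement to $S$. The Thom isomorphism gives, with any coefficients,
$$H^*(\widehat W)=\pi^*H^*(S)\oplus\zeta_!H^{*-4}(Z), \tag{4}$$
where $\zeta\colon Z\to\widehat W$ is the zero section of $L'$.

By (4), mod $2$ cohomology in degrees at most $2$ restricts injectively to $Z$. On $Z$, the tangent bundle of $\widehat W$ is stably $U\oplus T^v\mathbb P\oplus L'$. The last two summands have simply connected structure groups, and $U$ is spin because $U\oplus E$ is trivial. Hence $\widehat W$ is spin. Since $H^1(\widehat W;\mathbb Z/2)\to H^1(B;\mathbb Z/2)$ is onto, we can choose the spin structure to extend the given one on $B\times D^{d+1}$.

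**Proposition 6.1.** $\iota(B,g)=\pm\hat A(\widehat W)$.

*Proof.* We follow the idea of Lawson–Yau [LY]. Form $g^{\rm tot}$ on $\Sigma$ with a $G$-invariant horizontal distribution. Extend it to a $G$-invariant metric on $W$ that is a product near the boundary. Let $g^\varepsilon$ be the Cheeger deformation, that is, the quotient metric on $(W\times S^3(\varepsilon))/G=W$. It is again a product near the boundary.

At a given point, choose an orthonormal basis $(e_r)$ consisting of vectors normal to the orbit and of principal axes of the action map $\operatorname{Im}\mathbb H\to TW$. Let $\mu_r$ be the corresponding singular values, with $\mu_r=0$ for the normal vectors. Put $w_r=\varepsilon^2/(\varepsilon^2+\mu_r^2)$. O'Neill's formula gives
$$\operatorname{scal}(g^\varepsilon)\ \ge\ \sum_{r\ne s}w_rw_s\sec(e_r,e_s)+\varepsilon^{-2}\sum_{r\ne s}(1-w_r)(1-w_s). \tag{5}$$
The same inequality holds on $\Sigma$.

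*On $\Sigma$, the whole deformation has psc.* As $R\to\infty$, the curvature tensor of $g^{\rm tot}$ converges uniformly to that of the product of a fibre with a flat space. So all sectional curvatures are at least $-o(1)$, while planes tangent to a fibre have curvature at least some fixed $\kappa>0$. Since $d\ge5$, two of the vectors $e_r$ normal to the orbit can be chosen tangent to the fibre. They have $w_r=1$. Thus for one large $R$, the right side of (5) is positive for all $\varepsilon\in(0,\infty]$. Fix this $R$.

*On $W$, the metric $g^\varepsilon$ has psc for small $\varepsilon$.* Attach a cylinder to the boundary. If the claim fails, there are $\varepsilon_n\to0$ and points $x_n\in W$ of nonpositive scalar curvature.

Suppose first that $\operatorname{dist}(x_n,W^G)/\varepsilon_n$ is unbounded. The action is semifree, so the three singular values along the orbit are at least a constant times $\operatorname{dist}(x_n,W^G)$. Along a subsequence, the second term of (5) then tends to $+\infty$ while the first stays bounded. This is a contradiction.

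Otherwise, rescale by $\varepsilon_n^{-1}$. A subsequence converges smoothly to $((\mathbb R^l\oplus\mathbb H^c)\times S^3)/G$ with $c\geq1$. This space has nonnegative sectional curvature, and by (5) it has psc away from the fixed set. Through each fixed point there is a totally geodesic copy of $\mathbb H$ with the positively curved metric $d\rho^2+\frac{\rho^2}{1+\rho^2}g_{S^3}$. So the limit has psc everywhere, which is again a contradiction.

Thus $W$ has a psc metric whose boundary metric lies in the psc component of $g^{\rm tot}$. Additivity of the index gives the result. ∎

## 7. The $\hat A$-genus of the closed-up filling

Define power series $\psi(v)=\sum\psi_nv^n$ and $\chi(v)=\sum\chi_nv^n$ by
$$\psi\big(4\sinh^2\tfrac z2\big)=\frac{\sinh z}{z},\qquad \chi(\tanh^2z)=\frac{\tanh2z}{2z}.$$
In the next two formulas, expand first in the formal variable $a$. Square brackets denote extraction of a coefficient.
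$$\alpha_{b,i}=[a^{2i}v^{b+1}]\ \frac{a}{2\sinh(a/2)}\,\psi(v)\Big(1-\frac Av\Big)^{1/2},\qquad A=4\sinh^2\tfrac a2,$$
$$\ell_{b,i}=[a^{2i}v^{b+1}]\ \frac a{\tanh a}\,\chi(v)\Big(\frac{1-A/v}{1-Av}\Big)^{1/2},\qquad A=\tanh^2a .$$
Put $c_m=1/\big(2^{2m+1}(2^{2m-1}-1)\big)$. The polynomial $\hat A_m+c_mL_m$ does not involve $p_m$; see [KS, §2].

**Proposition 7.1.** $\displaystyle\hat A(\widehat W)=\pm\lambda\,(\alpha_{b,i}+c_m\ell_{b,i})\int_Na^{2i}$.

*Proof.* We use rational cohomology.

*Cohomology and signature.* Let $\sigma$ be the generator of $H^{3-j}(S^{3-j})$. Let $\tau\in H^{j+1}(S)$ be the Thom class of $D_+$, and put $\omega=\sigma\tau$. Then $\omega^2=0$.

Orient quaternionic line bundles so that the Euler class is $e=-c_2$. Their total Pontryagin class is then $(1+e)^2$. The bundles $L'$ and $L$ agree outside an open $4$-disc bundle with Thom class $\omega$. On each of its fibres they differ by a clutching map of degree $\pm\lambda$. So, after fixing the sign of $\lambda$,
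$$e(L')=e(L)+\lambda\omega .$$
Put $\xi=\zeta_!(1)$ and $x=\xi-\lambda\omega$ in $H^4(\widehat W)$. Then $x|_Z=e(L)$.

Let $\pm y_1,\dots,\pm y_b$ be the Chern roots of $E$, and put $P(x)=\prod_r(x-y_r^2)$. Then $H^*(Z)=H^*(S)[x]/P(x)$. By (4), $H^*(\widehat W)$ is free over $H^*(S)$ on $1,\xi,\dots,\xi^b$. The ideal $(\sigma)$ therefore has half the total dimension, and its square is zero. So $\operatorname{sign}\widehat W=0$, and
$$\hat A(\widehat W)=\int_{\widehat W}(\hat A_m+c_mL_m). \tag{6}$$

*Pontryagin classes.* Write $x=z^2$ formally, and define
$$\tilde p=(1+a^2)\cdot\frac{\prod_r(1+(z+y_r)^2)(1+(z-y_r)^2)}{1+4z^2}\cdot(1+\xi)^2\ \in H^*(\widehat W).$$
On $Z$, the three factors are the Pontryagin classes of $TS$, $T^v\mathbb P$ and $L'$. For the middle factor, this follows from $T^v\mathbb P\oplus\operatorname{Hom}_{\mathbb H}(L,L)=\operatorname{Hom}_{\mathbb H}(L,E)$. So $\tilde p=p(\widehat W)$ on $Z$.

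Let $Z'=\mathbb P(E\oplus\mathbb H)$ be the preimage under $\pi$ of the zero section of $D_-$. On $Z'$ we have $\omega=0$, and $x=\xi$ is the tautological class. The same formula, with one additional root $0$, shows that $\tilde p=p(\widehat W)$ on $Z'$.

The submanifold $Z$ is Poincaré dual to $\xi$. The submanifold $Z'$ is dual to $\pm\tau$, because the zero sections of $D_+$ and $D_-$ are homotopic in $S$. So each difference $p_n(\widehat W)-\tilde p_n$ annihilates the ideal $I=(\xi,\tau)$.

This ideal is the kernel of restriction to $B\times D^{d+1}$. For $n\ge1$, it contains $p_n(\widehat W)$ because $B$ is stably parallelisable. It contains $\tilde p_n$ because $\tilde p\equiv p(U)p(E)=1\pmod I$.

It follows that $p(\widehat W)$ and $\tilde p$ give the same value on every monomial with at least two factors. Only such monomials occur in (6), so we may evaluate (6) with $\tilde p$.

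*Integration.* Let $\operatorname{Res}$ denote the formal residue at $x=0$, taken after expanding in the nilpotent classes from $S$. With suitable orientations, $\int_Z\phi(x)=\int_S\operatorname{Res}\phi(x)\,dx/P(x)$. For a power series $h$ with coefficients in $H^*(S)$, we get
$$\int_{\widehat W}h(\xi)=\int_Z\frac{h(\xi)-h(0)}{\xi}=\int_S\operatorname{Res}\frac{h(x+\lambda\omega)\,dx}{(x+\lambda\omega)P(x)}. \tag{7}$$
The term with $h(0)$ has no residue because $b\geq1$.

Let $f(z)=2\sinh(z/2)$ or $f(z)=\tanh z$, and let $K_f$ be the multiplicative sequence of $z/f(z)$. Put $v(x)=f(z)^2$ and $F=\prod_rf(z+y_r)f(z-y_r)$. Then
$$K_f(\tilde p)=\frac a{f(a)}\cdot\frac{f(2z)}{2z}\cdot\frac{P(x)}F\cdot\frac{\xi}{v(\xi)}.$$
Insert this in (7), and use
$$\frac{dx}{v(x+\lambda\omega)}=\frac{dx}{v}-\lambda\omega\,\frac{dv}{v^2}.$$
The first summand contributes a class pulled back from $N$, whose integral over $S$ is zero. Hence
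$$\int_{\widehat W}K_f(\tilde p)=\pm\lambda\int_N\frac a{f(a)}\operatorname{Res}\frac{f(2z)}{2z}\,\frac{dv}{v^2F},$$
with a sign independent of $f$.

The relation $p(U)p(E)=1$ says that $a^{2n}+2\sum_ry_r^{2n}=0$ for all $n\ge1$. Apply it to $\log\big(f(z+y)f(z-y)/f(z)^2\big)$, which is a power series in $y^2$ without constant term. This gives
$$\frac1F=v^{-b}\Big(\frac{f(z+a)f(z-a)}{v}\Big)^{1/2}.$$
With $A=f(a)^2$, the product $f(z+a)f(z-a)$ equals $v-A$ for the first choice of $f$, and $(v-A)/(1-Av)$ for the second. Computing the residues in the coordinate $v$ gives $\alpha_{b,i}$ and $\ell_{b,i}$. ∎

## 8. Non-vanishing

**Proposition 8.1.** *Let $m\ge3$, $b=\lceil m/2\rceil$ and $i=\lfloor m/2\rfloor-1$. Then $\alpha_{b,i}+c_m\ell_{b,i}\ne0$.*

*Proof.* We compare $2$-adic valuations, as [GG2] does for $i=0$. Let $\nu$ be the $2$-adic valuation and $s(n)$ the binary digit sum. Then $\nu(n!)=n-s(n)$ and $\nu\binom{1/2}n=s(n)-2n$.

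*The $\hat A$-term.* The classical expansion of $\operatorname{arsinh}(w)/\sqrt{1+w^2}$ gives
$$\frac1{\psi(v)}=\sum_{n\ge0}(-1)^n\frac{n!^2}{(2n+1)!}\,v^n .$$
The $n$-th coefficient has valuation $-s(n)$. So $1/\psi(2v)\equiv1+v\pmod2$, and hence $\nu(\psi_n)=-n$.

Put $u=2\sinh(a/2)/a$. The series $\sum_rt_r(a/2)^{2r}/(2r)!$ with $t_r\in\mathbb Z_{(2)}$ form a ring in which $u$ is a unit. Therefore
$$\nu([a^{2r}]u^e)\ge s(r)-4r\qquad\text{for all }e\in\mathbb Z.$$
For $e=-1$, the coefficient is $(2-2^{2r})B_{2r}/(4^r(2r)!)$, so equality holds by the von Staudt–Clausen theorem. Now
$$\alpha_{b,i}=\sum_{n=0}^i(-1)^n\binom{1/2}n\,\psi_{b+1+n}\,[a^{2(i-n)}]u^{2n-1}.$$
The $n$-th term has valuation at least $-b-1-4i+n+s(n)+s(i-n)$, with equality for $n=0$. Since $s(n)+s(i-n)\ge s(i)$, the term $n=0$ has strictly smallest valuation. So
$$\nu(\alpha_{b,i})=-b-1-4i+s(i).$$
As $\nu(c_m)=-2b-2i-3$, it suffices to prove
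$$\nu(\ell_{b,i})\ne b+2-2i+s(i). \tag{8}$$

*The $L$-term.* Put $w=\tanh2z$, so that $w^2=4v/(1+v)^2$ and
$$\chi=\frac w{\operatorname{artanh}w}=\sum_re_rw^{2r}.$$
Here $e_0=1$ and $e_1=-\frac13$. Since $\frac1{2r+1}\equiv(-1)^r\pmod4$, we have $e_r\in4\mathbb Z_{(2)}$ for $r\ge2$.

Using $\frac{1-A/v}{1-Av}=1-\frac{A(1-v^2)}{v(1-Av)}$, we write $\ell_{b,i}=\sum_{r,n}T_{r,n}$, where
$$T_{r,n}=(-1)^ne_r\binom{1/2}n\,[a^{2i}v^{b+1+n}]\ \frac a{\tanh a}\,\frac{A^n}{(1-Av)^n}\,H_{r,n},\qquad H_{r,n}=\frac{(4v)^r(1-v^2)^n}{(1+v)^{2r}} .$$
The series $\tanh$ has $2$-integral coefficients, being the compositional inverse of $\operatorname{artanh}$. So the extracted coefficient is a $\mathbb Z_{(2)}$-linear combination of the numbers $[v^M]H_{r,n}$ with $M\ge b+1+2n-i>2n$.

Expanding $(1-v)^n=(2-(1+v))^n$ gives
$$H_{r,n}=\sum_{q=0}^n\pm\binom nq\,2^{2r+q}\,v^r(1+v)^{2n-2r-q}.$$
The terms with $2r+q\le2n$ are polynomials of degree at most $2n$. So $\nu([v^M]H_{r,n})\ge\max(2r,2n+1)$ for $M>2n$. For $r\ge2$, it follows that
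$$\nu(T_{r,n})\ge2+s(n)-2n+\max(4,2n+1)\ge4 .$$

If $r=0$, or if $r=1$ and $n\ge2$, then $H_{r,n}$ is itself a polynomial of degree at most $2n$, so $T_{r,n}=0$. It remains to evaluate $T_{1,0}$ and $T_{1,1}$. For $M\geq2$ we have $[v^M]H_{1,0}=4M(-1)^{M-1}$ and $[v^M]H_{1,1}=8(-1)^{M-1}$. This gives
$$\ell_{b,i}\equiv(-1)^{b+1}\tfrac43\,\vartheta\pmod{16},\qquad \vartheta=[a^{2i}]\Big((b+1)\,a\coth a+\frac a2\tanh2a\Big)\in\mathbb Z_{(2)}. \tag{9}$$
In particular, $\nu(\ell_{b,i})\ge2$.

*The case $m\ge10$.* Here $i\ge4$ and $b\le i+2$. The right side of (8) is at most $4-\nu(i!)\le1$, so (8) holds.

*The cases $5\le m\le9$.* We use (9) and the expansions
$$a\coth a=1+\tfrac13a^2-\tfrac1{45}a^4+\tfrac2{945}a^6-\cdots,\qquad \tfrac a2\tanh2a=a^2-\tfrac43a^4+\tfrac{32}{15}a^6-\cdots .$$

| $m$ | $(b,i)$ | $\vartheta$ | $\nu(\ell_{b,i})$ | $b+2-2i+s(i)$ |
|---|---|---|---|---|
| 5 | (3,1) | $7/3$ | 2 | 4 |
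| 6 | (3,2) | $-64/45$ | $\ge4$ | 2 |
| 7 | (4,2) | $-13/9$ | 2 | 3 |
| 8 | (4,3) | $2026/945$ | 3 | 2 |
| 9 | (5,3) | $676/315$ | $\ge4$ | 3 |

In each row, (8) holds.

*The cases $m=3,4$.* We have
$$\psi_3=\tfrac1{1512},\quad\psi_4=-\tfrac{23}{226800},\quad\chi_2=\tfrac{56}{45},\quad\chi_3=-\tfrac{244}{189},\quad\chi_4=\tfrac{17872}{14175}.$$
For $m=3$, the sum is $\psi_3+c_3\chi_3=\frac1{2976}$. For $m=4$,
$$\alpha_{2,1}=-\tfrac{\psi_3}{24}-\tfrac{\psi_4}2=\tfrac1{43200},\qquad \ell_{2,1}=\tfrac{\chi_3}3+\tfrac{\chi_2-\chi_4}2=-\tfrac{296}{675},$$
so the sum is $\frac1{60960}$. ∎

The value for $m=3$ agrees with the Eells–Kuiper coefficient $\frac1{5952}$ of [DHZ, GG2], whose normalisation contains an extra factor $\frac12$.

## 9. Proofs of the main results

**Proof of Theorem A.** Since $d\ge8$, we have $m\ge3$. Put $b=\lceil m/2\rceil$ and $i=\lfloor m/2\rfloor-1$. Take $j=0$ if $m=3$, and $j=2$ otherwise. This triple is allowed in Section 5, and $d_0=4b+j\le d$ by hypothesis.

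By (3) and Propositions 6.1, 7.1 and 8.1, there is a class
$$\gamma\in\pi_{4m-1-d_0}\mathcal R^{\rm sec}(S^{d_0})\qquad\text{with }\iota(\gamma)\ne0 .$$
Apply Proposition 4.1 a total of $d-d_0$ times to each multiple of $\gamma$. This gives elements of $\pi_k\mathcal R^{\rm sec}(S^d)$ on which $\iota$ takes infinitely many values.

If $k\le d-9$, then $d\ge2m+4\ge4\lceil m/2\rceil+2$. If $k\le3$ and $m\ge4$, then $d\ge4m-4\ge2m+4$. This proves the last assertion. ∎

**Proof of Corollary B.** (1) Take a class with $\iota\ne0$. Since $\iota$ factors through $H_k(\mathcal R^{\rm scal}(S^d);\mathbb Q)$, this class has infinite order in $\pi_k(\mathcal R)$ and in $H_k(\mathcal R)$.

For an orbit family $\phi_y^*g_\circ$, additivity identifies $\pm\iota$ with the $\hat A$-genus of the $S^d$-bundle over $S^{k+1}$ clutched by $\phi$. The Pontryagin classes of this total space vanish on a fibre, so all their products vanish. Its signature is zero, so its $\hat A$-genus is zero too (compare [HSS, Proposition 1.9]). Thus $\iota$ vanishes on the image of $\pi_k\mathrm{Diff}(S^d)$.

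By Ebin's slice theorem [Eb], $\mathcal R\to\mathcal R/\mathrm{Diff}_{x_0}$ is a principal bundle. Its long exact sequence gives the remaining claim.

(2) Here $d\geq10$, and Theorem A applies with $k=1$. Let $\mathcal R_0$ be the component of $g_\circ$. Let $\Gamma\subset\mathrm{Diff}^+(S^d)$ be its stabiliser, and let $\mathcal X$ be the homotopy quotient of $\mathcal R_0$ by $\Gamma$. There is an exact sequence
$$\pi_1\Gamma\to\pi_1\mathcal R_0\to\pi_1\mathcal X\to\pi_0\Gamma\to1 .$$
The group $\pi_0\Gamma\subset\Theta_{d+1}$ is finite, by Cerf and Kervaire–Milnor. So $\iota$ defines a nonzero homomorphism on a normal subgroup of finite index in $\pi_1\mathcal X$.

This homomorphism is conjugation invariant. Indeed, pulling back a loop of metrics by a fixed $\phi\in\Gamma$ changes $\iota$ by $\pm\hat A\big(S^1\times(D^{d+1}\cup_\phi D^{d+1})\big)=0$. By transfer, $H^1(\mathcal X;\mathbb Q)\ne0$.

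By the slice theorem, $\mathcal R_0/\Gamma$ is locally contractible, and the Leray sheaves of $\mathcal X\to\mathcal R_0/\Gamma$ have stalks $H^q(BK;\mathbb Q)$ for compact isometry groups $K$. These stalks are $\mathbb Q$ for $q=0$ and zero for $q=1$. Hence
$$H^1(\mathcal R_0/\Gamma;\mathbb Q)\cong H^1(\mathcal X;\mathbb Q)\ne0,$$
and $\pi_1(\mathcal R_0/\Gamma)$ is infinite. ∎
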